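\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{hyp}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tK}{\widetilde K}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
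\DeclareMathOperator{\im}{Im}

\title[Stabilization of nonlinear water waves with two scalar controls]{Rapid and finite-time stabilization of the nonlinear capillary-gravity water waves with two scalar controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fredholm backstepping stabilizes the linearized capillary-gravity water waves at any rate with two scalar controls. We prove that two scalar controls also stabilize the full quasilinear system. They are the amplitudes of two fixed pressure profiles, which can be supported in any interval. The feedback is an explicit, stationary, linear proportional-derivative law that measures only the surface elevation. For small data the closed-loop system has a unique global solution, which decays at the prescribed rate without loss of derivatives. Increasing the gain in time gives stabilization in any finite time. The number of controls and the regularity of the profiles are optimal. The main tool is a Cauchy matrix built on the symbol frozen at the actuator, which almost commutes with the quasilinear part of the equation.
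\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Fredholm backstepping method, which goes back to Coron and L\"u \cite{CL14,CL15}, produces feedback laws of finite rank that give a linear system any prescribed decay rate. Gagnon, Hayat, Xiang and Zhang \cite{GHXZ} extended it to skew-adjoint operators of every order $\alpha>1$. Their motivating example, of order $3/2$, is the linearization at rest of the capillary-gravity water waves system
\begin{equation}\label{WW}
\left\{\begin{aligned}
\partial_t\eta&=G(\eta)\psi,\\
\partial_t\psi&=-g\eta+\partial_x\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+w_1(t)B_1(x)+w_2(t)B_2(x).
\end{aligned}\right.
\end{equation}
Here $x\in\T=\R/2\pi\Z$, $\eta$ is the surface elevation and $\psi$ is the trace of the velocity potential. The operator $G(\eta)$ is the Dirichlet-to-Neumann map for a fluid of depth $h\in(0,\infty]$. The gravity is $g\ge0$ and the surface tension is $1$. The last two terms are, up to sign, an external pressure. Its profiles $B_1,B_2$ are fixed, and only the real amplitudes $w_1,w_2$ can be chosen. It is shown in \cite{GHXZ} that two controls stabilize the linearized system rapidly, and the conclusion of that paper points to the local rapid stabilization of the nonlinear system as the next goal. We solve this problem.

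It cannot be treated as a perturbation of the linear one. A bounded feedback of finite rank is compact and cannot make a unitary group decay exponentially, so the feedback has to be singular. The linear closed-loop semigroup of \cite{GHXZ} then acts only on spaces that differ from the state space by less than one derivative, while the nonlinear terms of \eqref{WW} lose $3/2$ derivatives. Even the local well-posedness of the closed-loop system is therefore part of the problem.

\subsection{Freezing the symbol at the actuator}

We use profiles with a single singularity, at $x=0$. After symmetrization at the top Sobolev level, the high frequencies obey an equation of the form
\[
\partial_tz+iL(t)z=w(t)\delta_0,\qquad w(t)\approx-\lambda z(t,0),
\]
where $L(t)$ has order $3/2$ and variable coefficients. Let $d(t,\xi)$ be its symbol at $x=0$, and let $Q$ be the matrix with off-diagonal entries $1/(i(d(t,p)-d(t,k)))$ in the Fourier basis. This is a time-dependent relative of the Cauchy matrix behind the backstepping transformation. Our main observation is that the commutator $[L-d,Q]$ is \emph{bounded and small}, because the symbol of $L-d$ vanishes at the point where $Q$ is singular. It follows that
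\[
\int|z(t,0)|^2dt\approx\int\|z(t)\|^2dt
\]
up to small and lower order terms. A damping at one point thus acts on high frequencies like a uniform damping. The low frequencies are handled by the backstepping gains.

A second idea gives existence and uniqueness. Differences of solutions have to be estimated $3/2$ derivatives below the top level, where the feedback is not defined. We write the feedback in terms of $\partial_t\eta$ instead of $\psi$. The primitive of the control is then a measurement of $\eta$, and it solves a problem of the same type exactly $3/2$ derivatives lower.

\subsection{Statement of the main results}

Here is a simplified statement. The precise ones are in Section \ref{sec:main}.

\begin{thm}
Let $s$ be large and let $I\subset\T$ be a nonempty open interval. There are profiles $B_1,B_2$ supported in $I$ and a constant $C$ with the following property. For every large $\lambda$ there are explicit continuous linear maps $\cD,\cP:H^{s+1/2}\to\R^2$ such that \eqref{WW}, with the feedback
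\[
(w_1,w_2)=\frac{d}{dt}\cD\eta+\cP\eta,
\]
has a unique global solution for all initial data of norm at most $e^{-C\lambda^{2/3}}$ in $H^{s+1/2}\times H^s$, and
\[
\|(\eta,\psi)(t)\|_{H^{s+1/2}\times H^s}\le e^{C\lambda^{2/3}}e^{-\lambda t/4}\|(\eta,\psi)(0)\|_{H^{s+1/2}\times H^s}.
\]
With a piecewise constant gain $\lambda(t)$, small solutions reach rest in any prescribed time.
\end{thm}

\subsection{Related works on the backstepping method}

Fredholm backstepping has been applied to semilinear and parabolic nonlinear equations \cite{CL14,CL15,HL,BH}. Volterra backstepping applies to quasilinear hyperbolic systems of first order \cite{CVKB}. For such systems, stability of the linearized closed loop does not always carry over to the nonlinear one \cite{CN15}.

The closest recent work is that of Gagnon, Hayat, Marx, Xiang and Zhang \cite{GHMXZ}. For linear systems, they compute the transformation by inverting a Cauchy matrix, bound its cost by $e^{C\lambda^{1/\alpha}}$ and deduce small-time null controllability. The product formula \eqref{gains} and the exponent $2/3$ are those of that linear theory. We reprove what we need from it. The use of increasing gains to reach zero in finite time is due to Coron and Nguyen \cite{CN17}. With constant coefficients, matrices like $Q$ appear in Hilbert's inequality \cite{MV} and in the Gramian feedbacks of \cite{Ko,Ur}. For the classical link between collocated singular feedback and observability, see \cite{AT}.

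\subsection{Related works on the control of water waves}

Reid \cite{Re} controlled the linearized system with a pressure of fixed profile. For the nonlinear system, Alazard, Baldi and Han-Kwan \cite{ABH} proved local exact controllability with a localized pressure; see \cite{Zhu,HP} for extensions. In these nonlinear results the control is an arbitrary function of $(t,x)$ in the control region, and it is not a feedback.

Alazard \cite{Al} proved that the pressure $\chi(x)\partial_t\eta$ makes the energy decay exponentially, and Ding and Zhao \cite{DZ} extended this to constant vorticity. These feedbacks have infinite rank, the rate is not arbitrary, and the solution is assumed to exist and to satisfy suitable bounds. A linear model of this damping is studied in \cite{AMW}. Our paradifferential reduction is the one of \cite{AM,ABZ,ABH}.

\subsection{Outline of the paper}

Section \ref{sec:main} states the results and Section \ref{sec:strategy} lists the steps of the proof. Section \ref{sec:linear} treats the linearized closed loop. Section \ref{sec:trace} proves the trace estimates, and Section \ref{sec:reduction} transfers them to water waves. Section \ref{sec:closed} proves the theorems. The appendices contain the paralinearization and the discussion of the profiles.

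\subsection{Notations and spaces}

We write $\hat f(n)$ for Fourier coefficients and $\la\xi\ra=(1+\xi^2)^{1/2}$. The space $H^\sigma$ consists of real functions modulo constants, with $\|f\|_{H^\sigma}^2=\sum_{n\ge1}n^{2\sigma}|\hat f(n)|^2$. We identify $f$ with $(\hat f(n))_{n\geq1}$ and take $\eta$ with zero mean. The usual Sobolev space is denoted by $H^\sigma(\T)$. We set
\[
X^\sigma=H^{\sigma+1/2}\times H^\sigma,\qquad u=(\eta,\psi),\qquad w=w_1+iw_2,\qquad Bw=w_1B_1+w_2B_2,
\]
and write \eqref{WW} as $\partial_tu=F(u)+(0,Bw)$.

For complex sequences, $\|z\|_r^2=\sum\la k\ra^{2r}|z_k|^2$ is the norm of $\ell^2_r$, $\|z\|=\|z\|_0$ and $\la z,y\ra=\sum z_k\bar y_k$. A sequence also denotes the corresponding diagonal operator, and $\one$ is the constant sequence. Norms such as $L^2X^\sigma$ are taken over $t\in(0,T)$.

Constants $C$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $s,g,h,B$. For $\lambda\ge1$, \emph{$C_\lambda$ denotes any constant of the form $e^{C\lambda^{2/3}}$}. Both may change from line to line.

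\section{Main results}\label{sec:main}

For $n\ge1$, let $M_n:\C\to\C$ be the $\R$-linear map $w\mapsto\widehat{Bw}(n)$.

\begin{hyp}\label{hypB}
Each $M_n$ is invertible, and $n^sM_n=M_\infty+O(1/n)$ with $M_\infty$ invertible.
\end{hyp}

The model example is $B_1=\sum n^{-s}\cos nx$, $B_2=\sum n^{-s}\sin nx$. Appendix \ref{app:profiles} gives examples supported in any interval around $0$, and the singular point can be moved by translation. The assumption contains the two-sided bound on the coefficients used in \cite{GHXZ}. The existence of the limit $M_\infty$ is an additional requirement.

For $n\ge1$ let $G_n=n\tanh(hn)$, with $G_n=n$ if $h=\infty$, and let $\omega_{\pm n}=\pm\sqrt{(g+n^2)G_n}$. For $\lambda\ge1$ and $k\in\Z^*$ define
\begin{equation}\label{gains}
K_k=-\lambda\prod_{j\in\Z^*\setminus\{k\}}\Big(1+\frac{i\lambda}{\omega_k-\omega_j}\Big),\qquad
\tK_k=\begin{cases}K_k,&|k|\le N,\\-\lambda,&|k|>N,\end{cases}\qquad N=\lceil\lambda^6\rceil .
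\end{equation}
The feedback law is
\begin{equation}\label{feedback}
w=\cK\eta:=\frac d{dt}\cD\eta+\cP\eta,
\end{equation}
where
\[
\cD\eta=\sum_{n\ge1}\frac{2\re\tK_n}{G_n}M_n^{-1}\hat\eta(n),\qquad
\cP\eta=\sum_{n=1}^N\frac{2\omega_n\im\tK_n}{G_n}M_n^{-1}\hat\eta(n).
\]
Both maps are continuous on $H^{s-1/4}$. A \emph{solution} on $[0,T]$ is a pair $(u,w)\in C([0,T];X^s)\times L^2(0,T;\C)$, with $\eta>-h$, that satisfies the equations in the sense of distributions.

\begin{thm}[Rapid stabilization]\label{thm:rapid}
There is $s_0$ such that the following holds for $s\ge s_0$ under Assumption \ref{hypB}. There are $C,\lambda_*>0$ such that, if $\lambda\ge\lambda_*$ and $\|u_0\|_{X^s}\le e^{-C\lambda^{2/3}}$, then \eqref{WW}, \eqref{feedback} has a unique solution on $[0,\infty)$ with $u(0)=u_0$. It satisfies
\begin{equation}\label{decay}
\|u(t)\|_{X^s}+\|w\|_{L^2(t,\infty)}\le e^{C\lambda^{2/3}}e^{-\lambda t/4}\|u_0\|_{X^s},\qquad t\ge0.
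\end{equation}
\end{thm}

\begin{thm}[Finite-time stabilization]\label{thm:finite}
Under the same assumptions there are $A,C>0$ with the following property. Let $T\in(0,1]$, and use \eqref{feedback} with $\lambda=8^jAT^{-3}$ on $(t_j,t_{j+1})$, where $t_j=T(1-2^{-j})$ and $j\ge0$. If $\|u_0\|_{X^s}\le e^{-C/T^2}$, then the closed-loop system has a unique solution on $[0,T]$ with $u(0)=u_0$, and
\[
u(T)=0,\qquad \|u\|_{L^\infty X^s}+\|w\|_{L^2}\le e^{C/T^2}\|u_0\|_{X^s}.
\]
\end{thm}

The order $e^{C/T^2}$ is that of the cost of fast controls for linear equations of order $3/2$; see \cite{Li}.

\begin{cor}\label{cor}
Under the same assumptions:
\begin{enumerate}
\item[(i)] For $T\in(0,1]$, any two states of norm at most $e^{-C/T^2}$ in $X^s$ are joined in time $T$ by a solution of \eqref{WW} with $w_1,w_2\in L^2(0,T)$.
\item[(ii)] If $B_1$ and $u_0$ are even and $B_2$ is odd, then $w_2=0$ in both theorems. Hence one scalar control stabilizes the waves in the tank $0<x<\pi$ with vertical walls.
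\end{enumerate}
\end{cor}

On the torus, one cannot use fewer controls or smoother profiles, whatever the control strategy.

\begin{prop}[Optimality]\label{prop:optimal}
Let $s\ge s_0$. Consider \eqref{WW} with $m$ profiles $B_1,\dots,B_m$, and define $M_n:\R^m\to\C\simeq\R^2$ as above. Suppose that for some $C,\gamma>0$ every small $u_0\in X^s$ is the initial value of a solution with $\|u(t)\|_{X^s}+\|w\|_{L^2(t,\infty)}\le Ce^{-\gamma t}\|u_0\|_{X^s}$. Then $|M_n^*e|\gtrsim n^{-s}|e|$ for all $n\ge1$ and $e\in\R^2$. In particular $m\ge2$, and the profiles do not all belong to $H^{s-1/2}$.
\end{prop}

\section{Strategy and outline}\label{sec:strategy}

After a linear change of the controls, we assume that $M_\infty=I$. Until Step (8), $\lambda$ is large and, unless stated otherwise, $T\le1$. The proof has the following steps.
\begin{enumerate}
\item Show that the linearized closed loop, with a source in $X^{s-3/2}$, decays in the weak norm $X^{s-3}$.
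\item Construct the multiplier $Q$ for a model equation with variable coefficients.
\item Deduce the existence and the size of the traces of its solutions.
\item Reduce the paralinearized water waves to this model.
\item Estimate the linear paradifferential problem at the levels $s$ and $s-3/2$.
\item Solve the closed-loop system locally in time by a contraction.
\item Bound the $X^s$ norm by the weak norm, and conclude with Step (1).
\item Iterate with increasing gains.
\end{enumerate}

\section{The linearized closed-loop system}\label{sec:linear}

\subsection{Some basic estimates}

The dispersion relation has derivative $\gtrsim\xi^{1/2}$ for $\xi\geq1$, so
\begin{equation}\label{gap}
|\omega_k-\omega_j|\gtrsim|k-j|(|k|+|j|)^{1/2}\ge|k-j|^{3/2}.
\end{equation}
Splitting the sum at $|j|=2\la k\ra$ gives
\begin{equation}\label{sum}
\sum_{j\ne k}\frac1{|k-j|(\la k\ra+\la j\ra)^{1/2}}\lesssim\la k\ra^{-1/2}\log(2+|k|)\lesssim\la k\ra^{-2/5}.
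\end{equation}
Hence the products \eqref{gains} converge, $K_{-k}=\overline{K_k}$, and
\begin{equation}\label{Kbounds}
\begin{gathered}
|K_k|\le\lambda\prod_{l\ge1}(1+C\lambda^2l^{-3})\le C_\lambda,\\
\sup_{|k|>N}|K_k+\lambda|\le\lambda\big(e^{C\lambda N^{-2/5}}-1\big)\lesssim\lambda^{-2/5}.
\end{gathered}
\end{equation}
On the half-plane $\Pi=\{\re\nu\ge-\lambda/2\}$, define the holomorphic functions
\[
\Theta(\nu)=\prod_{k\in\Z^*}\frac{\nu+i\omega_k}{\nu+i\omega_k+\lambda},\qquad\Theta_k(\nu)=\frac{\Theta(\nu)}{\nu+i\omega_k}.
\]
Each factor of $\Theta$ has modulus at most $1$ on $\Pi$. Thus $|\Theta_k|\le|\nu+i\omega_k+\lambda|^{-1}$, and \eqref{gap} gives $\sum_k|\Theta_k|\le C$ on $\Pi$. Moreover,
\[
\Theta-\sum_kK_k\Theta_k=1.
\]
Indeed, for finite products this is the partial fraction expansion of $1/\Theta$. One passes to the limit by dominated convergence, since the partial products of $K_k$ are also bounded by $C_\lambda$. This identity says that the gains $K_k$ shift the spectrum $\{-i\omega_k\}$ by $-\lambda$, as in the backstepping method. With \eqref{Kbounds}, it gives, for large $\lambda$,
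\begin{equation}\label{Delta}
\Delta:=\Theta-\sum_k\tK_k\Theta_k\quad\text{satisfies}\quad|\Delta-1|\le\tfrac12\quad\text{on }\Pi.
\end{equation}

\subsection{Step (1): decay in a weak norm}

Let $A_0u=(G(0)\psi,-g\eta+\eta_{xx})$.

\begin{prop}\label{prop:low}
Let $(u,w)\in C([0,T];X^s)\times L^2$ satisfy $\partial_tu=A_0u+(0,Bw)+f$ and $w=\cK\eta$, with $f\in L^2X^{s-3/2}$. Then
\[
\|e^{\lambda t/2}u\|_{L^2X^{s-3}}\le C_\lambda\big(\|u(0)\|_{X^s}+\|e^{\lambda t/2}f\|_{L^2X^{s-3/2}}\big).
\]
\end{prop}

\begin{proof}
Extend $u$ by $(1+t)u(0)$ on $[-1,0]$, by $(1+T-t)u(T)$ on $[T,T+1]$, and by zero elsewhere. Define $w$ and $f$ on $\R$ by the two equations. On $[-1,0]$ we have $\|f\|_{X^{s-3/2}}\le C_\lambda\|u(0)\|_{X^s}$. Set
\[
Z_{\pm n}=M_n^{-1}\hat\psi(n)\mp i\frac{\omega_n}{G_n}M_n^{-1}\hat\eta(n),\qquad n\ge1,
\]
and define $Y$ from $f$ in the same way. Then $\|Z\|_r\sim\|u\|_{X^{s+r}}$, and
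\[
\dot Z_k=-i\omega_kZ_k+w+Y_k,\qquad \cD\eta=\sum_k\frac{i\re\tK_k}{\omega_k}Z_k,\qquad\cP\eta=\sum_ki(\im\tK_k)Z_k.
\]
In the rest of this proof a hat denotes the Laplace transform $\int_\R e^{-\nu t}\cdot\,dt$. On the line $\re\nu=-\lambda/2$,
\[
\hat Z_k=\frac{\hat w+\hat Y_k}{\nu+i\omega_k},\qquad\hat w=\sum_k\gamma_k\hat Z_k,\qquad
\gamma_k(\nu)=\frac{i\nu}{\omega_k}\re\tK_k+i\im\tK_k .
\]
We have $\gamma_k=\tK_k+i(\nu+i\omega_k)\omega_k^{-1}\re\tK_k$, and $\sum_k\omega_k^{-1}\re\tK_k=0$ by symmetry. Substituting the first equation in the second and multiplying by $\Theta$ therefore gives $\hat w=\Omega(\nu)\hat Y$, where
\[
\Omega(\nu)y=\frac1{\Delta(\nu)}\sum_k\gamma_k(\nu)\Theta_k(\nu)y_k.
\]
Since $\im\tK_k=0$ for $|k|>N$, we have $|\gamma_k|\le C_\lambda\la\nu\ra/|\omega_k|$. By \eqref{Delta}, $\Omega$ is holomorphic on $\Pi$ and $|\Omega(\nu)y|\le C_\lambda\la\nu\ra\|y\|_{-3/2}$.

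At $\nu=-i\omega_k$, the functions $\Theta$ and $\Theta_j$, $j\neq k$, vanish, and $\gamma_k=\tK_k$. So $\Omega(-i\omega_k)y=-y_k$, and
\[
(\mathcal G(\nu)y)_k:=\frac{\Omega(\nu)y+y_k}{\nu+i\omega_k}
\]
is holomorphic on $\Pi$. It is bounded by $C_\lambda|\omega_k|\|y\|_{-3/2}$ when $|\nu+i\omega_k|\ge1/2$, and then on all of $\Pi$ by the maximum principle. Thus $\mathcal G$ is a holomorphic function on $\Pi$ with values in $\mathcal L(\ell^2_{-3/2},\ell^2_{-3})$, bounded by $C_\lambda$, and $\hat Z=\mathcal G\hat Y$. By the Paley--Wiener theorem, the values of $Y$ for $t>T$ do not contribute to $Z$ for $t<T$. Plancherel's theorem gives the result.
\end{proof}

\section{Trace estimates for a model with variable coefficients}\label{sec:trace}

In this section sequences are indexed by $\Z$. Fix a smooth function $\mu$ with $\mu'>0$, equal to $\xi^{3/2}$ for $\xi\ge1$ and to $-(1-\xi)^{3/2}$ for $\xi\le0$. For functions $e(\xi)$ and $a(x,\xi)=\sum_je_j(\xi)e^{ijx}$, set
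\[
|e|_*=\max_{l\le3}\sup_\xi\la\xi\ra^{l-3/2}|e^{(l)}(\xi)|,\qquad\tn a=\sum_j\la j\ra^4|e_j|_*.
\]
We consider a real symbol $a(t,x,\xi)$, absolutely continuous in $t$, such that
\begin{equation}\label{hypa}
\sup_t\tn{a}+\int_0^T\tn{\partial_ta}\,dt\le\e,
\end{equation}
with $\e$ small. The Weyl quantization of $\mu+a$ is the Hermitian matrix
\[
L_{pk}=\mu(k)\delta_{pk}+e_{p-k}\Big(\frac{p+k}2\Big).
\]
The model equation is
\begin{equation}\label{model}
\dot z+iL(t)z=w(t)b(t)+f,\qquad z(0)=z^0.
\end{equation}
The actuator $b$ and the sensors $\kappa$ are sequences, measured by
\[
\|\kappa\|_{\Sigma^m}=\sup_k\la k\ra^{-m}\big(|\kappa_k|+\la k\ra|\kappa_{k+1}-\kappa_k|\big),\qquad
|\kappa|_m=\sup_t\|\kappa\|_{\Sigma^m}+\int_0^T\|\dot\kappa\|_{\ell^\infty}dt.
\]
For example, $b=\one$ is the Dirac mass at $0$ and $\la z,\one\ra$ is the value at $0$.

\subsection{Step (2): the multiplier}

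Define the frozen symbol $d$ and the Hermitian matrices $Q$, $Q_\kappa$ by
\[
d(t,\xi)=\mu(\xi)+a(t,0,\xi),\qquad Q_{pk}=\frac1{i(d(p)-d(k))}\ \ (p\ne k),\qquad Q_{kk}=0,\qquad Q_\kappa=\kappa Q\bar\kappa.
\]

\begin{lem}\label{lem:Q}
\begin{enumerate}
\item[(i)] $Q$ is bounded on $\ell^2_{\pm3/4}$, $\|Qz\|\lesssim\|z\|_{-1/2}$, and $\|\dot Qz\|\lesssim\tn{\partial_ta}\,\|z\|_{-1/2}$.
\item[(ii)] $|Q\kappa|_{-2/5}\lesssim|\kappa|_0$.
\item[(iii)] If $\|\kappa\|_{\Sigma^0}\le1$ and $z\in\ell^2_{3/4}$, then
\[
\Big|\la i[L,Q_\kappa]z,z\ra-|\la z,\kappa\ra|^2+\|\kappa z\|^2\Big|\lesssim\e\|z\|\,\|\kappa z\|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Preliminaries.} For real $p,k$, let $J=\la p\ra+\la k\ra$ and let $e[p,k]=\int_0^1e'(k+\tau(p-k))d\tau$ be the divided difference. The mean of $\la\xi\ra^{\pm1/2}$ between $k$ and $p$ is comparable to $J^{\pm1/2}$. Therefore
\begin{equation}\label{divided}
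d[p,k]\sim J^{1/2},\qquad|e[p,k]|\lesssim|e|_*J^{1/2},\qquad|\nabla e[p,k]|\lesssim|e|_*J^{-1/2}.
\end{equation}
If $|p-k|\le J/4$, then $\la\xi\ra\sim J$ within distance $1$ of the segment from $k$ to $p$. In that case the second derivatives of $e[\cdot,\cdot]$ at $(p+\tau,k+\tau)$, $0\le\tau\le1$, are $O(|e|_*J^{-3/2})$.

We use the following criterion.
\begin{quote}
(H) If $|m(p,k)|\le1$ everywhere and $|\partial_pm|\le1/J$ for $|p-k|\le J/4$, then the matrix $m(p,k)/(p-k)$, with zero diagonal, has norm $O(1)$ on $\ell^2$.
\end{quote}
Indeed, this matrix equals $m(k,k)/(p-k)+O(1/J)$, and both $1/(p-k)$ and $1/J$ are bounded on $\ell^2$ by Hilbert's inequalities.

\emph{Proof of (i).} We have $iQ_{pk}=1/((p-k)d[p,k])$. The last two estimates follow from (H) with $m=\la k\ra^{1/2}/d[p,k]$ and $m=\la k\ra^{1/2}\dot d[p,k]/d[p,k]^2$. The matrix $\la p\ra^{3/4}|Q_{pk}|\la k\ra^{-3/4}$ is $O(|p-k|^{-3/2})$ when $|p-k|\le J/4$, and is $O(\la p\ra^{-3/4}\la k\ra^{-3/4})$ otherwise. So $Q$ is bounded on $\ell^2_{3/4}$, and on $\ell^2_{-3/4}$ by duality.

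\emph{Proof of (ii).} By \eqref{sum}, the sum of $|Q_{pk}|$ over $k$ is $O(\la p\ra^{-2/5})$. The same holds for $\dot Q$, with a factor $\tn{\partial_ta}$. It remains to bound
\[
(Q\kappa)_{p+1}-(Q\kappa)_p=\sum_k(Q_{p+1,k+1}-Q_{pk})\kappa_{k+1}+\sum_kQ_{pk}(\kappa_{k+1}-\kappa_k).
\]
By \eqref{divided}, $|Q_{p+1,k+1}-Q_{pk}|\lesssim J^{-3/2}/|p-k|$. In the second sum we use
\[
\frac1{|p-k|\la k\ra}\lesssim\frac1{\la p\ra}\Big(\frac1{|p-k|}+\frac1{\la k\ra}\Big).
\]
Both sums are then $O(\la p\ra^{-7/5}\|\kappa\|_{\Sigma^0})$.

\emph{Proof of (iii).} Let $E=L-d$. All the commutators below are bounded from $\ell^2_{3/4}$ to $\ell^2_{-3/4}$, so they can be computed on matrix entries. The matrix $i[d,Q_\kappa]$ has entries $\kappa_p\bar\kappa_k$ off the diagonal and $0$ on it. Its quadratic form is $|\la z,\kappa\ra|^2-\|\kappa z\|^2$. We have to bound
\[
[E,Q_\kappa]=[E,\kappa]Q\bar\kappa+\kappa Q[E,\bar\kappa]+\kappa[E,Q]\bar\kappa.
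\]
The $(k+j,k)$ entry of $[E,\kappa]$ is $O(\la j\ra^{7/2}|e_j|_*\la k\ra^{1/2})$. So $[E,\kappa]$ maps $\ell^2_{1/2}$ to $\ell^2$ with norm $O(\e)$. By (i) and duality, $Q$ maps $\ell^2$ to $\ell^2_{1/2}$. This handles the first term, and the second is minus its adjoint. It remains to prove the key estimate
\begin{equation}\label{key}
\|[E,Q]\|_{\mathcal L(\ell^2)}\lesssim\e.
\end{equation}

Let $(Sz)_p=z_{p-1}$. Since $d=\mu+\sum_je_j$,
\[
E=\sum_j(S^j-I)e_j+E',\qquad E'=\sum_jS^j\big(e_j(\cdot+j/2)-e_j\big).
\]
The operator $E'$ maps $\ell^2_{1/2}$ to $\ell^2$ and $\ell^2$ to $\ell^2_{-1/2}$, with norms $O(\e)$. By (i), $E'Q$ and $QE'$ have norm $O(\e)$. Next,
\begin{equation}\label{split}
[Q,(S^j-I)e_j]=[Q,S^j]e_j+(S^j-I)[Q,e_j].
\end{equation}
The matrix $S^{-1}[Q,S]$ has entries $Q_{p+1,k+1}-Q_{pk}$. By the preliminaries, (H) applies, up to a constant, to
\[
m(p,k)=\la k\ra^{3/2}\Big(\frac1{d[p+1,k+1]}-\frac1{d[p,k]}\Big).
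\]
Hence $[Q,S]$ maps $\ell^2_{-3/2}$ to $\ell^2$. Now $[Q,S^j]$ is a sum of $|j|$ terms $\pm S^{l}[Q,S]S^{l'}$ with $|l'|\le|j|$. So the first term in \eqref{split} has norm $O(\la j\ra^{5/2}|e_j|_*)$.

The matrix $[Q,e_j]$ has entries $i\,e_j[p,k]/d[p,k]$, up to a diagonal matrix of size $O(|e_j|_*)$. By \eqref{divided}, the $p$-derivative of this quotient is $O(|e_j|_*/J)$. So $(S-I)[Q,e_j]$ has norm $O(|e_j|_*)$, and the second term in \eqref{split} has norm $O(|j||e_j|_*)$. Summing over $j$ proves \eqref{key}.
\end{proof}

\subsection{Step (3): traces of solutions}

For small $\e$, the operator $iL+1:\ell^2_{r+3/2}\to\ell^2_r$ is an isomorphism for $|r|\le3/2$, being a small perturbation of $i\mu+1$. Thus $L(t)$ is self-adjoint with fixed domain $\ell^2_{3/2}$, and $\dot L\in L^1\mathcal L(\ell^2_{3/2},\ell^2)$. By Kato's theorem \cite{Ka}, it generates a unitary propagator that is uniformly bounded on $\ell^2_{3/2}$. By duality and interpolation, the propagator is bounded on $\ell^2_r$ for $|r|\le3/2$. In particular, \eqref{model} has at most one solution in $L^\infty\ell^2$.

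Call a solution \emph{regular} if $z\in L^\infty\ell^2_{3/4}$. For such a solution the trace $\la z,\kappa\ra$ is an absolutely convergent sum when $\kappa$ is bounded.

\begin{prop}\label{prop:trace}
Let $|b|_0\lesssim1$. For $z^0\in\ell^2$, $w\in L^2$ and $f\in L^1\ell^2$, equation \eqref{model} has a solution $z\in C([0,T];\ell^2)$. If $|\kappa|_0\le1$, the map $(z^0,w,f)\mapsto\la z,\kappa\ra\in L^2(0,T)$ extends continuously from regular solutions to all solutions. Set
\[
\cE=\|z^0\|+\|w\|_{L^2}+\|f\|_{L^1\ell^2},\qquad\cE_-=\|z\|_{L^\infty\ell^2_{-1/4}}.
\]
Then $\|z\|_{L^\infty\ell^2}\lesssim\cE$, and for $t\le T$,
\begin{gather}
\|z(t)\|^2=\|z^0\|^2+2\re\int_0^t\big(w\overline{\la z,b\ra}+\la f,z\ra\big),\label{energy}\\
\Big|\int_0^t\big(|\la z,\kappa\ra|^2-\|\kappa z\|^2\big)\Big|\lesssim\e T\cE^2+\cE^{3/2}\cE_-^{1/2},\label{equi}\\
\|\la z,\kappa\ra\|_{L^2}\lesssim\cE^{23/24}\big(\|z^0\|+\|f\|_{L^1\ell^2}+\sqrt T\cE\big)^{1/24}.\label{smallgain}
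\end{gather}
If moreover $|\kappa|_{-2/5}\le1$, then
\begin{equation}\label{weaktrace}
\|\la z,\kappa\ra\|_{L^2}^2\lesssim\cE\cE_-.
\end{equation}
\end{prop}

\begin{proof}
Data with $z^0\in\ell^2_{3/4}$, $w\in C^1$ and $f\in L^1\ell^2_{3/4}$ are dense, and they give regular solutions. Indeed, $y=w(iL+1)^{-1}b$ belongs to $W^{1,1}\ell^2_{3/4}$, and $z-y$ solves the equation with right-hand side $f+y-\dot y\in L^1\ell^2_{3/4}$. It therefore suffices to prove the estimates for regular solutions. Until the last paragraph of the proof, we include $\|z\|_{L^\infty\ell^2}$ in the definition of $\cE$.

A regular solution has $\dot z\in L^1\ell^2_{-3/4}$. Mollification in time then justifies \eqref{energy} and
\[
\frac d{dt}\la Q_\kappa z,z\ra=\la i[L,Q_\kappa]z,z\ra+2\re\big(w\la Q_\kappa b,z\ra\big)+2\re\la f,Q_\kappa z\ra+\la\dot Q_\kappa z,z\ra.
\]
We integrate this identity. By Lemma \ref{lem:Q}(i), the boundary terms and the last two terms contribute $O(\cE\cE_-)$. By Lemma \ref{lem:Q}(iii),
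\begin{equation}\label{master}
\Big|\int_0^t\big(|\la z,\kappa\ra|^2-\|\kappa z\|^2\big)\Big|\lesssim\e\int_0^T\|z\|\|\kappa z\|+\cE\|\la z,Q_\kappa b\ra\|_{L^2}+\cE\cE_-.
\end{equation}
Suppose first that $|\kappa|_{-2/5}\le1$. Then $\|\kappa z\|\lesssim\cE_-$. By Lemma \ref{lem:Q}(ii), $(Q_\kappa b)_k=O(\la k\ra^{-4/5})$, so $Q_\kappa b$ is bounded in $\ell^2_{1/4}$. Thus \eqref{master} gives \eqref{weaktrace}.

If only $|\kappa|_0\le1$, then $|Q_\kappa b|_{-2/5}\lesssim1$ by Lemma \ref{lem:Q}(ii). We apply \eqref{weaktrace} to this sequence, and \eqref{master} gives \eqref{equi}.

In particular $\|\la z,b\ra\|_{L^2}\lesssim\cE$. By \eqref{energy}, $\|z\|^2_{L^\infty\ell^2}\lesssim(\|z^0\|+\|w\|_{L^2}+\|f\|_{L^1\ell^2})\cE$, so the two definitions of $\cE$ are equivalent. Finally, integrating \eqref{model} gives $\|z\|_{-3/2}\lesssim\|z^0\|+\|f\|_{L^1\ell^2}+\sqrt T\cE$. Since $\|z\|_{-1/4}\le\|z\|^{5/6}\|z\|_{-3/2}^{1/6}$, estimate \eqref{smallgain} follows from \eqref{equi}.
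\end{proof}

\section{Reduction of the water waves system}\label{sec:reduction}

\subsection{Paralinearization}

Fix an even smooth function $\chi$, supported in $[-1/10,1/10]$ and equal to $1$ near $0$. For a function $a(x)$ and $m\in\R$, the Bony--Weyl operator $\Op(a\xi^m)$ acts on $(\hat f(n))_{n\ge1}$ by the matrix
\[
\chi\Big(\frac{n-k}{n+k}\Big)\,\hat a(n-k)\Big(\frac{n+k}2\Big)^m,\qquad n,k\ge1.
\]
We write $T_a=\Op(a)$ and $D=\Op(\xi)$, so that $\partial_x=iD$. Only comparable frequencies $n,k$ interact. The following facts are obtained by Taylor expansion of the entries in $(n-k)/n$.
\begin{enumerate}
\item[(P1)] $\Op(a\xi^m)$ has order $m$ on the Sobolev scale, with norm $O(\|a\|_{H^1(\T)})$.
\item[(P2)] We have
\[
\Op(a\xi^m)\Op(\tilde a\xi^{l})=\Op\Big(a\tilde a\,\xi^{m+l}+\frac1{2i}(m\,a\tilde a_x-l\,a_x\tilde a)\xi^{m+l-1}\Big)
\]
up to an operator of order $m+l-2$. This remainder is bilinear in $(a,\tilde a)$, has norm $O(\|a\|_{H^3(\T)}\|\tilde a\|_{H^3(\T)})$, and vanishes if both functions are constant.
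\item[(P3)] If $\|a\|_{H^2(\T)}\lesssim1$, then $\Op(a\xi^m)$ and its transpose map a sequence $n^l+O(n^{l-1})$ to $a(0)n^{l+m}+O(n^{l+m-1})$.
\end{enumerate}

With $u=(\eta,\psi)$ we associate the coefficients
\[
U=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-U\eta_x,\qquad c=(1+\eta_x^2)^{-3/4}.
\]
For $v=(\zeta,\phi)$, let $\varpi=\phi-T_U\zeta$ be the good unknown, and define $\cA(u)v$ by
\begin{equation}\label{defA}
\begin{aligned}
(\cA(u)v)_1&=G(0)\varpi-T_V\partial_x\zeta,\\
(\cA(u)v)_2&=T_U(\cA(u)v)_1-g\zeta+\partial_xT_{c^2}\partial_x\zeta-T_V\partial_x\varpi .
\end{aligned}
\end{equation}
Then $\cA(u)$ maps $X^\sigma$ to $X^{\sigma-3/2}$, and $\cA(0)=A_0$. Set $R(u)=F(u)-\cA(u)u$. The next lemma is a form of the paralinearization of \cite{AM,ABZ}. It is proved in Appendix \ref{app:para}, where $s_0$ is fixed.

\begin{lem}\label{lem:para}
The map $u\mapsto(U,V,c-1)$ vanishes at $0$ and has bounded derivative from a small ball of $X^{s-3/2}$ to $H^6(\T)^3$. For $u,u'$ in a small ball of $X^s$,
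\[
\|R(u)\|_{X^s}\lesssim\|u\|_{X^s}^2,\qquad\|R(u)-R(u')\|_{X^{s-3/2}}\lesssim\|u-u'\|_{X^{s-3/2}}.
\]
\end{lem}

\subsection{Step (4): symmetrization}

In the rest of this section $u$ is a given function such that
\begin{equation}\label{hypu}
\|u\|_{L^\infty X^{s-3/2}}+\|\partial_tu\|_{L^2X^{s-3/2}}\le\e\le\e_0,
\end{equation}
where $\e_0$ is small and independent of $\lambda$. We write $\cA=\cA(u)$. For $\sigma\in\{s,s-3/2\}$ let
\[
\rho_\sigma=c^{(2\sigma-1)/3},\qquad\Lambda_\sigma=\Op(\rho_\sigma\xi^\sigma),\qquad\Lambda=\Op(c\xi^{3/2}).
\]
Define $z=\cZ_\sigma v$, a sequence on $\Z$, by
\begin{gather*}
y_1=\Lambda_\sigma\varpi,\qquad y_2=\Lambda\Lambda_\sigma D^{-1}\zeta,\\
z_n=\hat y_1(n)-i\hat y_2(n),\qquad z_{1-n}=\hat y_1(n)+i\hat y_2(n),\qquad n\ge1.
\end{gather*}
By (P1), $\cZ_\sigma$ is within $O(\e)$ of its value at $u=0$. So it is an isomorphism from $X^{\sigma+r}$ to $\ell^2_r$ for $|r|\le3$.

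\begin{lem}\label{lem:sym}
There is a symbol $a$ satisfying \eqref{hypa}, with $C\e$ in place of $\e$, such that $v\in L^\infty X^\sigma$ solves $\partial_tv=\cA v+f$ if and only if $z=\cZ_\sigma v$ solves $\dot z+iLz=\cR z+\cZ_\sigma f$. Here
\begin{equation}\label{Rbound}
\|\cR(t)z\|\lesssim\big(\e+\|\partial_tu(t)\|_{X^{s-3/2}}\big)\|z\|+\|z\|_{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
We compute $\cR=(\partial_t\cZ_\sigma+\cZ_\sigma\cA+iL\cZ_\sigma)\cZ_\sigma^{-1}$, so we may take $f=0$. Write $\equiv$ for equality up to terms that satisfy \eqref{Rbound}. By \eqref{defA},
\[
\partial_t\zeta=G(0)\varpi-iT_VD\zeta,\qquad\partial_t\varpi=-DT_{c^2}D\zeta-iT_VD\varpi-g\zeta-T_{\partial_tU}\zeta.
\]
The terms with time derivatives of the coefficients satisfy \eqref{Rbound}. So do those with $g$ and with $G(0)-D$. By (P2), the transport terms commute with the change of unknowns up to admissible errors. Hence
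\[
\partial_ty_2\equiv\Lambda y_1-i\Op(V\xi)y_2,\qquad\partial_ty_1\equiv-\Lambda_\sigma DT_{c^2}D^2(D^{-1}\zeta)-i\Op(V\xi)y_1.
\]
Up to order $1$, (P2) gives $\Lambda^2=\Op(c^2\xi^3)$ and $DT_{c^2}D^2=\Op(c^2\xi^3+icc_x\xi^2)$. Up to order $\sigma+1$, the symbol of $\Lambda_\sigma DT_{c^2}D^2-\Lambda^2\Lambda_\sigma$ is therefore
\[
\frac1i\big((2\sigma-1)\rho_\sigma cc_x-3c^2\partial_x\rho_\sigma\big)\xi^{\sigma+2}=0.
\]
The remainders have norm $O(\e)$ and $D^{-1}\zeta\in H^{\sigma+3/2}$. So $\partial_ty_1\equiv-\Lambda y_2-i\Op(V\xi)y_1$, that is,
\[
\partial_t(y_1\mp iy_2)\equiv-i\Op(\pm c\xi^{3/2}+V\xi)(y_1\mp iy_2).
\]
Accordingly we choose
\[
\mu(\xi)+a(t,x,\xi)=\begin{cases}c(t,x)\xi^{3/2}+V(t,x)\xi,&\xi\ge1,\\-c(t,-x)(1-\xi)^{3/2}+V(t,-x)(1-\xi),&\xi\le0,\end{cases}
\]
and interpolate smoothly on $[0,1]$, with $a$ linear in $(c-1,V)$. The matrix $L$ differs from the Bony--Weyl matrices only in entries $(k+j,k)$ with $j\neq0$ and $|j|\gtrsim\la k\ra$. These entries are $O(\la j\ra^{3/2}|e_j|_*)$, so they form an operator of norm $O(\e)$.
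\end{proof}

We now compute the actuator and the sensor in these variables. Let $\rho(t)=\rho_s(t,0)$.

\begin{lem}\label{lem:BK}
There are sequences with $|\kappa|_{-2/5}+|\kappa'|_0+|b|_0\lesssim1$ such that the following holds, with $\R$-linear remainders.
\begin{enumerate}
\item[(i)] $\cZ_s(0,Bw)=\rho w\one+O(|w|/\la k\ra)$. For $v\in X^{s+3/4}$ and $z=\cZ_sv$,
\[
\cD(\cA v)_1+\cP\zeta=-\frac\lambda\rho\la z,\one\ra+\lambda\la z,\kappa\ra+O(C_\lambda\|z\|_{-1/4}).
\]
\item[(ii)] $\cZ_{s-3/2}\cA(0,BW)=Wb+O(|W|/\la k\ra)$. For $v\in X^{s-3/4}$ and $z=\cZ_{s-3/2}v$,
\[
\cD\zeta=\lambda\la z,\kappa'\ra+O(C_\lambda\|z\|),\qquad\cP\zeta=O(C_\lambda\|z\|).
\]
\end{enumerate}
\end{lem}

\begin{proof}
All coefficients below are evaluated at $x=0$. We have $\widehat{Bw}(n)=n^{-s}w+O(n^{-s-1}|w|)$, so (P3) gives the first formula in (i). The vector $\cA(0,BW)$ has first component $G(0)BW$ and good unknown $-T_V\partial_xBW$. At the level $\sigma=s-3/2$, (P3) gives $\hat y_1(n)=-iV\rho_\sigma n^{-1/2}W$ and $\hat y_2(n)=c\rho_\sigma W$, up to $O(|W|/n)$. This is the first formula in (ii).

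By Assumption \ref{hypB}, \eqref{Kbounds} and the Cauchy--Schwarz inequality,
\[
\cD\zeta=-2\lambda\sum n^{s-1}\hat\zeta(n)+O(C_\lambda\|\zeta\|_{H^{s-5/4}}),\qquad\cP\zeta=O(C_\lambda\|\zeta\|_{H^{s-5/4}}).
\]
At the level $s$, we apply (P3) to the transposes. Up to $O(\|z\|_{-1/4})$,
\begin{align*}
\sum n^{s-1}\widehat{G(0)\varpi}(n)&=\frac1\rho\sum\hat y_1(n)=\frac1{2\rho}\la z,\one\ra,\\
\sum n^{s-1}\widehat{T_V\partial_x\zeta}(n)&=\frac{iV}{c\rho}\sum n^{-1/2}\hat y_2(n).
\end{align*}
Since $\hat y_2(n)=\frac i2(z_n-z_{1-n})$, this proves (i). At the level $\sigma=s-3/2$ we get in the same way $\sum n^{s-1}\hat\zeta(n)=(c\rho_\sigma)^{-1}\sum\hat y_2(n)+O(\|z\|)$, which proves (ii). The bounds on the time derivatives follow from \eqref{hypu} and Lemma \ref{lem:para}.
\end{proof}

\subsection{Step (5): the linear paradifferential problem}

Consider
\begin{equation}\label{linear}
\partial_tv=\cA v+(0,Bw)+f,\qquad v=(\zeta,\phi),\qquad w\in L^2(0,T).
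\end{equation}

\begin{prop}\label{prop:linear}
Assume \eqref{hypu}. There is $T_\lambda\ge1/C_\lambda$ with the following properties.
\begin{enumerate}
\item[(i)] For $v_0\in X^s$ and $f\in L^2X^s$, equation \eqref{linear} has a unique solution in $L^\infty X^s$ with $v(0)=v_0$. It is continuous in $X^s$, and
\[
\|v\|_{L^\infty X^s}\le C_0\big(\|v_0\|_{X^s}+\|w\|_{L^2}+\|f\|_{L^2X^s}\big).
\]
Moreover $\cK\zeta\in L^2$. With $z=\cZ_sv$, for almost every $t$,
\begin{equation}\label{output}
\cK\zeta=-\frac\lambda\rho\la z,\one\ra+\lambda\la z,\kappa\ra+O\big(C_\lambda(\|z\|_{-1/4}+\|f\|_{X^s})\big).
\end{equation}
If $T\le T_\lambda$, then
\begin{equation}\label{gain1}
\|\cK\zeta\|_{L^2}\le\tfrac14\|w\|_{L^2}+C_\lambda\big(\|v_0\|_{X^s}+\|f\|_{L^2X^s}\big).
\end{equation}
\item[(ii)] Let $v\in L^\infty X^s$ solve \eqref{linear} with $v(0)=0$ and $f\in L^1X^{s-3/2}$. Set $W(t)=\int_0^tw$. If $T\le T_\lambda$, then
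\begin{align*}
\|v\|_{L^2X^{s-3/2}}&\le C_0\big(\|W\|_{L^2}+\|f\|_{L^1X^{s-3/2}}\big),\\
\Big\|\cD\zeta+\int_0^t\cP\zeta\Big\|_{L^2}&\le\tfrac14\|W\|_{L^2}+C_\lambda\|f\|_{L^1X^{s-3/2}}.
\end{align*}
\end{enumerate}
The constant $C_0\geq1$ does not depend on $\lambda$.
\end{prop}

\begin{proof}
(i) By Lemmas \ref{lem:sym} and \ref{lem:BK}, $z$ solves \eqref{model} with $b=\rho\one$ and source
\[
\tilde f=\cR z+O(|w|/\la k\ra)+\cZ_sf.
\]
The norm of $\cR(t)$ has integral $O(\sqrt T)$. Existence, uniqueness and the first bound follow from Proposition \ref{prop:trace} and Duhamel's formula.

We have $\cK\zeta=\cD(\cA v)_1+\cP\zeta+\cD f_1$ when $z$ is regular, and Lemma \ref{lem:BK}(i) then gives \eqref{output}. In general, approximate the data of \eqref{model} as in Proposition \ref{prop:trace}. The corresponding functions $\cZ_s^{-1}z$ solve \eqref{linear} with data converging in $X^s\times L^2\times L^1X^s$. The left side of \eqref{output} converges in distributions, and each term on the right converges in $L^1$. So \eqref{output} holds.

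Let $m=\|v_0\|_{X^s}+\|f\|_{L^2X^s}$. Then $\|\tilde f\|_{L^1\ell^2}\lesssim m+\sqrt T\|w\|_{L^2}$. By \eqref{output} and \eqref{smallgain},
\[
\|\cK\zeta\|_{L^2}\le C_\lambda\big(m+\|w\|_{L^2}\big)^{23/24}\big(m+\sqrt T\|w\|_{L^2}\big)^{1/24}.
\]
Young's inequality gives \eqref{gain1} when $T\le1/C_\lambda$.

(ii) The function $\tilde v=v-(0,BW)$ has the same first component $\zeta$ as $v$, and
\[
\partial_t\tilde v=\cA\tilde v+\cA(0,BW)+f,\qquad\tilde v(0)=0.
\]
Since $B_1,B_2\in H^{s-3/4}$, we have $\tilde v\in L^\infty X^{s-3/4}$. By Lemmas \ref{lem:sym} and \ref{lem:BK}(ii), $z=\cZ_{s-3/2}\tilde v$ is a regular solution of \eqref{model} with control $W$. Let $m=\|f\|_{L^1X^{s-3/2}}$. As in (i), $\|z\|_{L^\infty\ell^2}\lesssim m+\|W\|_{L^2}$, which gives the first bound, and the source is $O(m+\sqrt T\|W\|_{L^2})$ in $L^1\ell^2$. Lemma \ref{lem:BK}(ii), estimate \eqref{smallgain} and Young's inequality give the second bound.
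\end{proof}

\section{Well-posedness and stability of the closed-loop system}\label{sec:closed}

\subsection{Step (6): local well-posedness}

\begin{prop}\label{prop:lwp}
There are $T_\lambda',\delta_\lambda\ge1/C_\lambda$ such that, if $\|u_0\|_{X^s}\le\delta_\lambda$, then \eqref{WW}, \eqref{feedback} has a solution on $[0,T'_\lambda]$ with $u(0)=u_0$ and
\[
\|u\|_{L^\infty X^s}+\|w\|_{L^2}\le C_\lambda\|u_0\|_{X^s}.
\]
Two solutions with the same initial value coincide as long as one of them has norm at most $\delta_\lambda$.
\end{prop}

\begin{proof}
Let $T\le T_\lambda$ and $\varrho=4C_\lambda\|u_0\|_{X^s}$, with the constant $C_\lambda$ of \eqref{gain1}. Let $\mathcal S$ be the set of pairs $(u,w)$ such that $u(0)=u_0$ and
\[
\|u\|_{L^\infty X^s}\le3C_0\varrho,\qquad\|\partial_tu\|_{L^2X^{s-3/2}}\le C_1\varrho,\qquad\|w\|_{L^2}\le\varrho.
\]
For $(u,w)\in\mathcal S$, solve
\[
\partial_tv=\cA(u)v+(0,Bw)+R(u),\qquad v(0)=u_0,
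\]
and set $\Phi(u,w)=(v,\cK\zeta)$. We have $\|R(u)\|_{L^2X^s}\lesssim\varrho^2$. By Proposition \ref{prop:linear}(i), $\Phi$ maps $\mathcal S$ to itself if $C_1$ is a large constant and $\varrho\le1/C_\lambda$.

Take a second pair $(u',w')$. The difference $v-v'$ solves \eqref{linear} with control $w-w'$ and source
\[
f=(\cA(u)-\cA(u'))v'+R(u)-R(u').
\]
By Lemma \ref{lem:para}, $\|f\|_{L^1X^{s-3/2}}\lesssim\sqrt T\|u-u'\|_{L^2X^{s-3/2}}$. Equip $\mathcal S$ with the distance
\[
\Big\|\int_0^t(w-w')\Big\|_{L^2}+\frac1{4C_0}\|u-u'\|_{L^2X^{s-3/2}}.
\]
It is complete by weak compactness. By Proposition \ref{prop:linear}(ii), $\Phi$ contracts this distance by a factor $1/2$ when $T\le1/C_\lambda$. Its fixed point is a solution, and it is continuous in $X^s$ by Proposition \ref{prop:linear}(i).

Now take two solutions that agree at some time, where their norm is at most $\delta_\lambda$. On a short interval after that time, both are small in $X^s$ and satisfy \eqref{hypu}. Both are fixed points of $\Phi$, and the same contraction estimate shows that they coincide there. A connectedness argument ends the proof.
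\end{proof}

\subsection{Step (7): exponential stability}

\begin{prop}\label{prop:apriori}
There is $\e_\lambda\ge1/C_\lambda$ such that every solution of \eqref{WW}, \eqref{feedback} on $[0,T]$, $T\le1$, with $\e:=\|u\|_{L^\infty X^s}+\|w\|_{L^2}\le\e_\lambda$ satisfies
\begin{equation}\label{apriori}
\|e^{\lambda t/2}u\|_{L^\infty X^s}+\|e^{\lambda t/2}w\|_{L^2}\le C_\lambda\|u(0)\|_{X^s}.
\end{equation}
\end{prop}

\begin{proof}
By the equation, \eqref{hypu} holds with $C\e$ in place of $\e$, and $u$ solves \eqref{linear} with $f=R(u)$. Set
\[
v=e^{\lambda t/2}u,\qquad z=\cZ_sv,\qquad\tilde w=e^{\lambda t/2}w,\qquad\cN=\|z\|_{L^\infty\ell^2}+\|\tilde w\|_{L^2}.
\]
Then
\[
\dot z+iLz=\rho\tilde w\one+\frac\lambda2z+\tilde f,\qquad\tilde f=\cR z+O(|\tilde w|/\la k\ra)+e^{\lambda t/2}\cZ_sR(u).
\]
We apply Proposition \ref{prop:trace} with $\cE\lesssim\lambda\cN$. By \eqref{Rbound} and Lemma \ref{lem:para},
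\[
\int_0^T|\la\tilde f,z\ra|\lesssim\e\cN^2+\cN\cE_-.
\]
By \eqref{output} and \eqref{weaktrace}, the feedback law reads
\begin{equation}\label{wtrace}
\tilde w=-\frac\lambda\rho\la z,\one\ra+e,\qquad\|e\|_{L^2}\le C_\lambda\big(\e\cN+\cN^{1/2}\cE_-^{1/2}\big).
\end{equation}
Insert this in \eqref{energy}, and use $\|\la z,\one\ra\|_{L^2}\lesssim\lambda\cN$ and $\cE_-\le\cN$. We get
\[
\|z(t)\|^2+2\lambda\int_0^t|\la z,\one\ra|^2\le\|z(0)\|^2+\lambda\int_0^t\|z\|^2+C_\lambda\big(\e\cN^2+\cN^{3/2}\cE_-^{1/2}\big).
\]
By \eqref{equi} with $\kappa=\one$, we may replace $\int_0^t\|z\|^2$ by $\int_0^t|\la z,\one\ra|^2$, which is absorbed by the left side. Together with \eqref{wtrace}, this gives
\[
\cN^2\le C_\lambda\big(\|u(0)\|_{X^s}^2+\e\cN^2+\cN^{3/2}\cE_-^{1/2}\big).
\]
For $\e\le1/C_\lambda$ we deduce $\cN\le C_\lambda(\|u(0)\|_{X^s}+\cE_-)$.

Next we interpolate in space and in time:
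\[
\cE_-\lesssim\cN^{11/12}\|v\|_{L^\infty X^{s-3}}^{1/12},\qquad
\|v\|_{L^\infty X^{s-3}}^2\le\|u(0)\|_{X^s}^2+C\lambda\cN\|v\|_{L^2X^{s-3}}.
\]
The second inequality uses $\|\partial_tv\|_{L^2X^{s-3}}\lesssim\lambda\cN$. By Young's inequality,
\[
\cN\le C_\lambda\big(\|u(0)\|_{X^s}+\|v\|_{L^2X^{s-3}}\big).
\]
Finally, apply Proposition \ref{prop:low} with $f=(\cA(u)-A_0)u+R(u)$. Since $\|f\|_{X^{s-3/2}}\lesssim\e\|u\|_{X^s}$, it gives
\[
\|v\|_{L^2X^{s-3}}\le C_\lambda\big(\|u(0)\|_{X^s}+\e\cN\big).
\]
For $\e\le1/C_\lambda$, the last two inequalities imply \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rapid}]
Let $\|u_0\|_{X^s}\le1/C_\lambda$, with a sufficiently large constant. Suppose that a solution exists on $[0,T]$, $0\le T<1$, and satisfies \eqref{apriori}. Proposition \ref{prop:lwp} extends it to $[0,\min(T+T'_\lambda,1)]$, where it has size at most $C_\lambda\|u_0\|_{X^s}\le\min(\e_\lambda,\delta_\lambda)$. Proposition \ref{prop:apriori} then gives \eqref{apriori} on the longer interval, with the same constant as before. After finitely many steps we have a solution on $[0,1]$ that satisfies \eqref{apriori}.

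For $\lambda\ge\lambda_*$, the constant in \eqref{apriori} is at most $e^{\lambda/4}$. So $\|u(1)\|_{X^s}\le e^{-\lambda/4}\|u_0\|_{X^s}$, and we can repeat the argument on each interval $[j,j+1]$. This gives global existence and \eqref{decay}. Uniqueness follows from Proposition \ref{prop:lwp}.
\end{proof}

\subsection{Step (8): stabilization in finite time}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $C$ be the constant of Theorem \ref{thm:rapid}. Set $\lambda_j=8^jAT^{-3}$ and $m_j=C\lambda_j^{2/3}=4^jCA^{2/3}T^{-2}$. We have $\lambda_j(t_{j+1}-t_j)/4=4^jAT^{-2}/8$. Choose $A\ge\lambda_*$ so large that this is at least $9m_j$. If $\|u(t_j)\|_{X^s}\le e^{-m_j}$, Theorem \ref{thm:rapid} applies on $[t_j,t_{j+1}]$ and gives
\[
\|u(t_{j+1})\|_{X^s}\le e^{-8m_j}\|u(t_j)\|_{X^s}=e^{-2m_{j+1}}\|u(t_j)\|_{X^s}.
\]
Let $\|u_0\|_{X^s}\le e^{-m_0}$. By induction, the solution exists and is unique on $[0,T)$, and $\|u(t_j)\|_{X^s}\le e^{-2m_j}\|u_0\|_{X^s}$ for $j\ge1$. By \eqref{decay}, on $[t_j,t_{j+1}]$ the norms of $u$ in $L^\infty X^s$ and of $w$ in $L^2$ are at most $e^{m_0}\|u_0\|_{X^s}$ if $j=0$, and at most $e^{-m_j}\|u_0\|_{X^s}$ if $j\ge1$. Hence $u(t)\to0$ as $t\to T$, $w\in L^2(0,T)$, and the stated bound holds.
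\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
System \eqref{WW} is invariant under $(\eta,\psi,w)(t)\mapsto(\eta,-\psi,w)(T-t)$. So (i) follows by using Theorem \ref{thm:finite} forward on $[0,T/2]$ and backward on $[T/2,T]$. In case (ii), each $M_n$ commutes with complex conjugation. The closed-loop system is then invariant under $x\mapsto-x$, $w\mapsto\bar w$. By uniqueness, $u$ is even and $w$ is real.
\end{proof}

\section{Conclusion}

Two scalar controls, the smallest possible number, stabilize the nonlinear capillary-gravity water waves at any rate and in finite time. The feedback keeps the backstepping gains on finitely many modes, and replaces them on the others by their limit, a collocated damping. The quasilinear terms are controlled by the commutator estimate \eqref{key}.

The result is local, and we have not tried to lower $s_0$. The proof uses the fact that the profiles have a single singular point. We do not know whether Theorem \ref{thm:rapid} holds for all profiles that satisfy only the two-sided bounds of the linear theory \cite{GHXZ}.

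\appendix

\section{Proof of Lemma \ref{lem:para}}\label{app:para}

\emph{The Dirichlet-to-Neumann operator.} Set
\[
\Gamma(\eta)\psi=G(\eta)\psi-G(0)(\psi-T_U\eta)+\partial_xT_V\eta.
\]
We use the following known result, due to Alazard and M\'etivier \cite{AM}; see \cite[Section 2.1]{ABH} for the present setting. There is $\sigma_0$ such that, for $\sigma\ge\sigma_0$ and $\eta$ in a small ball of $H^\sigma$,
\begin{equation}\label{AM}
\|G(\eta)\psi\|_{H^{\sigma-1}}+\|\Gamma(\eta)\psi\|_{H^{\sigma+1}}\lesssim\|\psi\|_{H^\sigma}.
\end{equation}
The choice of paraproduct is irrelevant here, since two choices differ by an operator of order $-3$ when the coefficient is in $H^4(\T)$. We take $s_0=\max(\sigma_0+3/2,9)$.

We need derivatives with respect to $\eta$. After flattening the domain, the variational definition of $G(\eta)$ shows that it is analytic in $\eta$, from a small ball of $W^{1,\infty}$ to $\mathcal L(H^{1/2},H^{-1/2})$. So, for $\|\psi\|_{H^\sigma}\le1$, the map $\eta\mapsto\Gamma(\eta)\psi$ has bounded derivatives of all orders from a small ball of $H^\sigma$ to $H^{-1/2}$.

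Let $f(\tau)$ be the $j$-th dyadic block of $\Gamma(\eta+\tau\dot\eta)\psi$, where $|\tau|\le1$ and $\eta,\dot\eta$ are small in $H^\sigma$. Then $\|f\|_{L^2}\lesssim2^{-j(\sigma+1)}$ and $\|f^{(l)}\|_{L^2}\le C(l)2^{j/2}$. The Landau--Kolmogorov inequality
\[
\|f'(0)\|\le C(l)\big(\sup\|f\|^{1-1/l}\sup\|f^{(l)}\|^{1/l}+\sup\|f\|\big),
\]
with $l$ large, gives $\|f'(0)\|_{L^2}\lesssim2^{-j(\sigma+3/4)}$. The same argument applies to $G(\eta)\psi$. On a smaller ball we obtain
\begin{equation}\label{dAM}
\|d_\eta G(\eta)[\dot\eta]\psi\|_{H^{\sigma-3/2}}+\|d_\eta\Gamma(\eta)[\dot\eta]\psi\|_{H^{\sigma+1/2}}\lesssim\|\dot\eta\|_{H^\sigma}\|\psi\|_{H^\sigma}.
\end{equation}
With $\sigma=s-3/2$, this proves the statement on $(U,V,c)$.

The first component of $R$ is $R_1=\Gamma(\eta)\psi-T_{V_x}\eta$. Since $\Gamma(0)=0$, estimate \eqref{dAM} with $\sigma=s$ gives $\|R_1\|_{H^{s+1/2}}\lesssim\|u\|_{X^s}^2$. Estimates \eqref{AM} and \eqref{dAM} with $\sigma=s-3/2$ give the Lipschitz bound in $H^{s-1}$.

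\emph{The Bernoulli equation.} For a smooth function $\Psi$ and $y$ with zero mean, let $\mathcal B_\Psi(y)=\Psi(y)-T_{\Psi'(y)}y$. For $\sigma\ge3$ and $y$ bounded in $H^\sigma$,
\begin{equation}\label{bony}
\|\mathcal B_\Psi(y)\|_{H^{\sigma+2}}\lesssim\|y\|_{H^\sigma}^2,\qquad\|d\mathcal B_\Psi(y)\dot y\|_{H^\sigma}\lesssim\|\dot y\|_{H^1}.
\end{equation}
The first estimate is Bony's paralinearization theorem \cite{Bo}. The second follows from
\[
d\mathcal B_\Psi(y)\dot y=\big(\Psi'(y)-T_{\Psi'(y)}\big)\dot y-T_{\Psi''(y)\dot y}\,y,
\]
from (P1), and from $\|(a-T_a)f\|_{H^\sigma}\lesssim\|a\|_{H^\sigma(\T)}\|f\|_{H^1}$. Take
\[
\Psi_1(y)=\frac y{\sqrt{1+y^2}},\qquad\Psi_2(y_1,y_2,y_3)=-\frac{y_2^2}2+\frac{(y_3+y_1y_2)^2}{2(1+y_1^2)}.
\]
Then $\Psi_1'(\eta_x)=c^2$. At $y=(\eta_x,\psi_x,G(\eta)\psi)$ we have $\Psi_2'=(UV,-V,U)$. By \eqref{defA},
\[
R_2=T_UR_1+\partial_x\mathcal B_{\Psi_1}(\eta_x)+\mathcal B_{\Psi_2}(y)+\big(T_{UV}\partial_x-T_V\partial_xT_U\big)\eta.
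\]
By (P2), the last operator has order $0$, and it is bilinear in $(U,V)$. Apply \eqref{bony} with $\sigma=s-1/2$ to $\Psi_1$ and with $\sigma=s-1$ to $\Psi_2$. This gives the quadratic bound for $R_2$ in $H^s$ and the Lipschitz bound in $H^{s-3/2}$. \qed

\section{On the control profiles}\label{app:profiles}

\emph{Localized profiles.} Let $I$ be an open interval containing $0$. The functions $\sum n^{-s}\cos nx$ and $\sum n^{-s}\sin nx$ are smooth away from $0$. Multiply them by an even cut-off function, supported in $I$ and equal to $1$ near $0$. This changes their Fourier coefficients by $O(n^{-\infty})$, so only finitely many of the coefficients with $n\ge1$ can vanish. To remove these zeros, add a small multiple of a narrow even bump function to the first profile, and a small multiple of its derivative to the second. The resulting profiles are supported in $I$, are respectively even and odd, and satisfy Assumption \ref{hypB}.

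\begin{proof}[Proof of Proposition \ref{prop:optimal}]
Fix $n\geq1$ and a unit vector $e\in\C\simeq\R^2$. Let
\[
Y=\re\big(\bar e\,\hat\psi(n)\big)-i\frac{\omega_n}{G_n}\re\big(\bar e\,\hat\eta(n)\big).
\]
By Lemma \ref{lem:para}, $\dot Y=-i\omega_nY+(M_n^*e)\cdot w+O(\|u\|_{X^s}^2)$ for small solutions. Since $Y(t)\to0$ and $\|w\|_{L^1(0,\infty)}\lesssim\|u_0\|_{X^s}$,
\[
|Y(0)|\lesssim|M_n^*e|\,\|u_0\|_{X^s}+\|u_0\|_{X^s}^2,
\]
with constants that may depend on $C$ and $\gamma$. Take $u_0=(0,2\delta\re(e\exp(inx)))$. Then $Y(0)=\delta$ and $\|u_0\|_{X^s}=\delta n^s$. Letting $\delta\to0$ gives $|M_n^*e|\gtrsim n^{-s}$. Hence $M_n$ has rank two, and $\sum_nn^{2s-1}\sum_j|\hat B_j(n)|^2=\infty$.
\end{proof}

\end{document}
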